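\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\def\R{\mathbb{R}}
\def\dd{\mathrm{d}}
\def\ep{\varepsilon}
\def\E{\mathcal{E}}
\def\ee{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Stability of $\R^k\times$ cigar under Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 35B35}
\keywords{Stability, Ricci flow, cigar soliton, flying wing.}

\begin{abstract}
We consider Ricci flows which start $C^0$-close to the product of $\R^k$, $k\geq1$, with Hamilton's cigar. No symmetry and no sign of the curvature is assumed. If the perturbation is small and decays faster than $(\log s)^{-2}$, where $s$ is the distance from the axis of tips, then the flow is immortal and converges back to the soliton. This rate is optimal: perturbations of order $(\log s)^{-2}$ can prevent convergence, and in dimension three they can produce a flying wing as a long time limit. We treat the axis as a moving front and control it by an almost monotone exponential integral.
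\end{abstract}

\maketitle

\section{Introduction}
Let $(\Sigma,g_\Sigma)$ be Hamilton's cigar \cite{HamSurf} and let $k\geq1$. The product metric
$$\bar g=|\dd y|^2+\dd s^2+\tanh^2\!s\,\dd\theta^2\qquad\text{on }M=\R^k\times\Sigma$$
is a steady Ricci soliton. Its scalar curvature attains the maximal value $4$ along the axis $\{s=0\}$, and for large $s$ it approaches the flat cylinder $\R^{k+1}\times\mathbb S^1$. This paper is about the behavior for large times of the solution with bounded curvature to
\begin{equation}\label{RF}\tag{RF}
\begin{cases}
\,\partial_t g(t)=-2\Ric(g(t))&\text{on }M,\ t>0,\\
\,g(0)=g_0,
\end{cases}
\end{equation}
when $g_0$ is near $\bar g$. We always assume that $g_0-\bar g$ is smooth and that each of its covariant derivatives is bounded. Our constants do not depend on these bounds. The solution exists for a short time and is unique \cite{Shi,ChenZhu}.

A perturbation changes the speed at which the cigar burns down, and different parts of the axis may drift arbitrarily far from their unperturbed positions. We therefore compare metrics locally and up to diffeomorphisms.

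\begin{definition}\label{close def}
A metric $g$ on $M$ is \emph{$\sigma$-close to the soliton} if for every $p\in M$ there are $\bar p\in M$ and an embedding $\varphi\colon B_{\bar g}(\bar p,1/\sigma)\to M$ with $\varphi(\bar p)=p$ and $\|\varphi^*g-\bar g\|_{C^{\lfloor1/\sigma\rfloor}}\leq\sigma$.
\end{definition}

We begin with long time existence.

\begin{theorem}\label{thm exist}
For every $\sigma>0$ there is $\ep=\ep(\sigma,k)>0$ such that, if
\begin{equation}\label{small}
|g_0-\bar g|_{\bar g}\leq\frac{\ep}{\log^2(2+s)}\qquad\text{on }M,
\end{equation}
then the solution to \eqref{RF} exists for all $t\geq0$ and is $\sigma$-close to the soliton for all $t\geq1$.
\end{theorem}

The main result is that slightly faster decay gives convergence.

\begin{theorem}\label{thm conv}
There is $\ep=\ep(k)>0$ with the following property. Suppose that $g_0$ satisfies \eqref{small} and
\begin{equation}\label{decay}
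\sup_{\{s\geq r\}}|g_0-\bar g|_{\bar g}=o\big((\log r)^{-2}\big)\qquad\text{as }r\to\infty.
\end{equation}
Then $g(t)$ is $\sigma(t)$-close to the soliton with $\sigma(t)\to0$ as $t\to\infty$. For every fixed $p\in M$, the pointed manifolds $(M,g(t),p)$ converge smoothly, in the sense of Cheeger and Gromov, to $(M,\bar g)$ with base point on the axis.
\end{theorem}

Note that no decay is required along $\R^k$. The rate in \eqref{decay} cannot be weakened. Recall that a \emph{flying wing} is a three-dimensional steady gradient soliton which is asymptotic to a sector of angle strictly between $0$ and $\pi$.

\begin{theorem}\label{thm sharp}
There is $c=c(k)>0$ such that for every small $\ep>0$ there is a metric $g_0$ satisfying \eqref{small} whose Ricci flow is immortal and has
$$\limsup_{t\to\infty}\,\sup_M R(\cdot,t)\geq4+c\,\ep .$$
For fixed $\ep$ and $m$, the metric $g_0$ can be chosen arbitrarily close to $\bar g$ in $C^m(M)$. If $k=1$, then $(M,g(t_j),p_j)$ converges to a flying wing for suitable $p_j\in M$ and $t_j\to\infty$.
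\end{theorem}

Fixing $\ep$, we see that the weight in \eqref{small} cannot be dropped either.

\begin{corollary}
There are $\sigma>0$ and metrics $g_0^j$, asymptotic to $\bar g$ as $s\to\infty$ and converging to $\bar g$ uniformly with all derivatives, such that each of their Ricci flows fails to be $\sigma$-close to the soliton at arbitrarily large times.
\end{corollary}

\textbf{Outline.}
We solve the heat equation along the flow for a map $X=(Y,x)\colon M\to\R^k\times\R$. On the soliton, $X$ collapses the circles and has image $\{x\geq2t\}$. The axis thus becomes a planar front which moves with speed $2$. For the perturbed flow the image is the region above a graph, and the geometry becomes flat quickly ahead of this graph.

The height $a(y,t)$ of the front can be read off from the area of the fibres of $Y$. The Bochner formula and the Gauss--Bonnet theorem give
$$\partial_ta-\Delta a=\frac{4\pi}{\text{length of the circles ahead}}+\text{errors}.$$
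The errors are bounded by the size $\delta$ of the perturbation ahead and by an average of $|\nabla a|^2$ over the recent past. They are nonlocal, so the comparison principle does not apply. However, for a large constant $\lambda$, suitably weighted integrals of $e^{\pm\lambda(a-2t)}$ are almost non-increasing. This holds in all slightly rotated coordinate systems, and it implies a Huygens principle for the front.

When the speed is known up to an error $\delta$, a ray can turn by about $\sqrt\delta$ on each dyadic scale. At time $T$ there are about $\log T$ such scales. If $\delta\log^2T$ is small, all rays are nearly parallel, and a Liouville theorem for $\partial_ta=\Delta a+|\nabla a|^2$ shows that the front flattens. If $\delta\log^2T$ stays bounded below, two rays can be led along spirals until they meet at a definite angle. The resulting corner is the flying wing.

For $k=0$ the flow is a scalar equation, and convergence to the cigar was studied by L.-F. Wu \cite{Wu}, S.-Y. Hsu \cite{Hsu}, and L. Ma and I. Witt \cite{MaWitt}. A. Chau and O. Schn\"urer \cite{ChauSchn} treated K\"ahler perturbations of rotationally symmetric steady K\"ahler solitons. A. Deruelle \cite{Deruelle} proved dynamical stability of strictly stable steady solitons with $\Ric\geq0$ whose scalar curvature tends to zero at infinity, for perturbations in an exponentially weighted $L^2$-space. His theorem covers the Bryant soliton. It does not cover $\R^k\times\Sigma$, which is not strictly stable and has constant curvature along the axis. Flying wings were constructed by Y. Lai \cite{LaiWing}. She showed in \cite{LaiSym} that their edges are modelled on $\R\times\Sigma$, and proved a local stability theorem which says that the circle symmetry improves along the flow. The soliton $\R^k\times\Sigma$ is also a backward limit of the compact ancient solutions in \cite{BBLL}. We know of no earlier nonlinear stability theorem for it when $k\geq1$, even for compactly supported perturbations.

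The equation $\partial_ta=\Delta a+|\nabla a|^2$ and its Cole--Hopf transform are familiar from the stability theory of bistable reaction-diffusion fronts, see H. Matano, M. Nara and M. Taniguchi \cite{MNT} and, for systems, B. de Rijk and J. van Winden \cite{RW}. There the state ahead of the front is exponentially stable. In our case it is only neutrally stable, and this causes the logarithmic threshold. The absorption of quadratic gradient terms by a sufficiently convex function goes back, for Ricci flow, to W.-X. Shi \cite{Shi}. O. Schn\"urer, F. Schulze and M. Simon \cite{SSS} turned it into a monotone integral near Euclidean space. We use these two devices in Lemma \ref{far lem} and Theorem \ref{mon thm}. Solutions of the heat equation serve as splitting maps in \cite{Bamler}, and as approximate Killing fields in \cite{Brendle,LaiSym}. The combination of the Bochner formula with the Gauss--Bonnet theorem on level sets is due to D. Stern \cite{Stern}. Logarithmic spirals as obstructions for almost isometric maps appear in the work of F. John \cite{John}.

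Sections \ref{nota sec} and \ref{evol sec} contain notation and evolution equations. In Section \ref{short sec} we reduce to smoothly small initial data. The region ahead of the front is treated in Section \ref{far sec}, and limits which split are identified in Section \ref{limit sec}. We derive the equation for the front in Section \ref{front sec} and the Huygens principle in Section \ref{int sec}. Theorems \ref{thm exist} and \ref{thm conv} are proved in Section \ref{conv sec}, and Theorem \ref{thm sharp} in Section \ref{wing sec}.

\section{Notation}\label{nota sec}
The letters $C$ and $c$, and the constants in $O(\cdot)$, depend only on $k$ and on the order of the derivatives involved. On $M$, norms and derivatives refer to $g(t)$. On Euclidean spaces they are the Euclidean ones. We write points of $\R^{k+1}$ as $(y,x)\in\R^k\times\R$ and put $\ee=(0,1)$.

We set $\Box=\nabla_t-\Delta$, where $\nabla_t$ is the time derivative in Uhlenbeck's gauge, so that $\nabla_tg=0$. The maximum principle is applied to functions which are bounded above, on complete flows of bounded curvature. By \emph{interior estimates} we mean the derivative estimates for linear parabolic systems on backward neighborhoods of a small fixed size. For these and other standard facts, including Hamilton's compactness theorem, see \cite{CLN}.

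With $\varrho=\sinh s$, the Ricci flow of $\bar g$ is
$$\bar g(t)=|\dd y|^2+\frac{\dd\varrho^2+\varrho^2\dd\theta^2}{e^{4t}+\varrho^2}.$$
We put
$$\bar x=\tfrac12\log(e^{4t}+\varrho^2),\qquad\bar\omega=\frac{\varrho^2\,\dd\theta}{e^{4t}+\varrho^2},\qquad\bar V=(\dd y^1,\ldots,\dd y^k,\dd\bar x,\bar\omega).$$
Direct computation gives $\Box\bar x=0$, $\Box\bar\omega=0$, and
\begin{equation}\label{model}
R=4e^{-2(\bar x-2t)},\qquad\nabla^2\bar x=\tfrac12\Ric=\tfrac R4g_\Sigma,\qquad|\dd\bar x|^2=|\bar\omega|^2=1-\tfrac R4 .
\end{equation}
The map $(y,\bar x)$ pushes the volume measure forward to $2\pi$ times Lebesgue measure on $\{x\geq2t\}$.

\section{Evolution Equations}\label{evol sec}
Given a solution to \eqref{RF}, let $X=(Y,x)\colon M\to\R^k\times\R$ and the one-form $\omega$ solve
$$\Box X=0,\quad\Box\omega=0,\qquad X(0)=(y,\log\cosh s),\quad\omega(0)=\tanh^2\!s\,\dd\theta,$$
with $X-X(0)$ and $\omega$ bounded on compact time intervals. For one-forms, $\Box\omega=0$ is the Hodge heat equation, and $\Box$ commutes with taking the differential of a function. We call
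$$V=(V^1,\ldots,V^{k+2})=(\dd Y^1,\ldots,\dd Y^k,\dd x,\omega)$$
the \emph{frame}, although it degenerates at some points. Its Gram matrix is $G^{\alpha\beta}=\langle V^\alpha,V^\beta\rangle$. The usual commutation formulae give
\begin{equation}\label{evol}
\Box G^{\alpha\beta}=-2\langle\nabla V^\alpha,\nabla V^\beta\rangle,\qquad\Box\nabla V^\alpha=2\Rm(\nabla V^\alpha).
\end{equation}
Here $\Rm(h)_{ij}=R_{ipjq}h_{pq}$, with the sign for which $\Rm(g)=\Ric$. The second equation holds separately for the symmetric and the antisymmetric part. For a function $\Psi$ on $\R^{k+1}\times\R$ we have
\begin{equation}\label{chain}
\Box\big(\Psi(X,t)\big)=\partial_t\Psi-\sum_{\alpha,\beta\leq k+1}G^{\alpha\beta}\partial_\alpha\partial_\beta\Psi .
\end{equation}
Finally, $\Box R=2|\Ric|^2$ and $\Box\Delta x=2\langle\Ric,\nabla^2x\rangle$, so that
\begin{equation}\label{harnack}
\Box\big(R-4\Delta x+4-4|\nabla x|^2\big)=2|\Ric-2\nabla^2x|^2\geq0 .
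\end{equation}
The expression in parentheses vanishes on the soliton.

\section{Short Time Existence}\label{short sec}
In the next definition, $v$ is the expected speed of the front. It is constant except in Section \ref{wing sec}.

\begin{definition}
Let $v\colon\R^{k+1}\to\R$ be smooth, let $\delta_0\geq0$ be a non-increasing function, and put $\bar G=\diag(1,\ldots,1,v^2/4)$. The triple $(g_0,v,\delta_0)$ is \emph{$\ep$-admissible} if $\|g_0-\bar g\|_{C^m(M)}\leq C_m\ep$ for all $m$,
$$|G-\bar G\circ X|\leq\delta_0(x)+Ce^{-2x}\qquad\text{at }t=0,$$
and, for $x\geq0$,
$$\delta_0(x)+|v(y,x)-2|\leq\frac{C\ep}{\log^2(2+x)},\qquad|Dv|^2+|D^2v|\leq(1+x)^{-3/2}.$$
\end{definition}

\begin{lemma}\label{reduce lem}
Let $g_0$ satisfy \eqref{small} with $\ep$ small. Then the flow exists on $[0,1]$, and $g(1)$ is isometric to a metric $g_0'$ such that $(g_0',2,\delta_0)$ is $\ep$-admissible for some $\delta_0$. If \eqref{decay} holds, we may take $\delta_0(r)=o((\log r)^{-2})$.
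\end{lemma}

\begin{proof}
Let $\tilde g=\bar g(t)+h$ be the Ricci--DeTurck flow with background $\bar g(t)$ and initial value $g_0$. With derivatives and curvature taken with respect to $\bar g(t)$, it satisfies
$$\nabla_th-\tilde g^{ij}\nabla_i\nabla_jh=\Rm*h+\nabla h*\nabla h .$$
It exists as long as $|h|$ is small, and $|\nabla^mh|\leq C_mt^{-m/2}\sup|h|$ for $t\leq1$; see \cite{Shi,Simon} and, for a moving background, \cite[Appendix A]{BK}. For small $|h|$ we have $(\partial_t-\tilde g^{ij}\nabla_i\nabla_j)|h|^2\leq C|h|^2$. Hence $|h|\leq C\ep$ on $[0,1]$, and for every $r\geq0$
$$|h|^2\leq e^{Ct}\Big(\sup_{\{s\geq r\}}|h(0)|^2+C\ep^2e^{r-\log\cosh s}\Big).$$
Thus $|h(1)|\leq C\sup_{\{s\geq r\}}|h(0)|+C\ep e^{-r/2}$ on $\{s\geq2r\}$. The metric $\tilde g(1)$ is isometric to $g(1)$. We pull it back by the isometry between $\bar g$ and $\bar g(1)$, which changes $s$ by at most $2$, and use \eqref{model}.
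\end{proof}

From now on all initial data are $\ep$-admissible with $\ep$ small.

\begin{definition}
The flow is \emph{$\sigma$-standard} at time $t$ if $g(t)$ is $\sigma$-close to the soliton and the embeddings in Definition \ref{close def} can be chosen so that also $\|\varphi^*V(t)-\bar V(0)\|_{C^{\lfloor1/\sigma\rfloor}}\leq\sigma$.
\end{definition}

If the flow is $\sigma$-standard on $[0,T]$ with $\sigma$ small, the injectivity radius is bounded below. By Shi's estimates, all derivatives of $\Rm$ and $V$ are bounded independently of $T$. The argument of Lemma \ref{reduce lem} also shows that admissible flows and their frames converge to $(\bar g(t),\bar V)$ as $\ep\to0$, uniformly with all derivatives on every bounded time interval.

\section{Estimates ahead of the Front}\label{far sec}
In this section the flow is $\sigma$-standard on $[0,T]$, and $\sigma$ is small.

\begin{lemma}\label{structure lem}
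The map $Y(\cdot,t)$ is a fibre bundle over $\R^k$ whose fibres are planes. On each fibre $x$ is proper and has exactly one critical point, a nondegenerate minimum, which we call the \emph{tip}. The other level sets are circles of length at most $C$. The minimal value $u(y,t)$ is smooth, and
\begin{equation}\label{u est}
|\nabla u|+|\partial_tu-2|\leq C\sigma .
\end{equation}
Put $z=x-u(Y,t)\geq0$. Every point lies within distance $\frac65z+C$ of the tip of its fibre.
\end{lemma}

\begin{proof}
The gradients $\nabla Y^i$ are almost orthonormal and $g(t)$ is complete. So $Y$ is a trivial bundle, and its fibres are connected. In the charts of Definition \ref{close def}, the gradient of $x$ along the fibres has length at least $\frac12$ where $s\geq1$ and at least $\frac56$ where $s\geq2$. Where $s\leq3$, the function $x$ is strictly convex along each fibre and has one critical point there.

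By the maximum principle $x$ is bounded below. Hence every descending gradient line in a fibre ends at a nondegenerate minimum. The basins of the minima are open, so there is only one. The gradient lines have length at most $\frac65z+C$, which gives properness. It follows that the level sets are connected, and the charts show that they are circles of bounded length.

At the tip we have $\dd x=\partial_iu\,\dd Y^i$ and $\partial_tu=\Delta x-\partial_iu\,\Delta Y^i$. Together with \eqref{model} this gives \eqref{u est}.
\end{proof}

The image of $X(\cdot,t)$ is the region $\{x\geq u(y,t)\}$. Its boundary is the \emph{front}. Since $u(\cdot,0)=0$, we have $x\geq\frac74t$ on $M$. If a point corresponds in its chart to a bounded value of $s$, then this chart contains the tip of its fibre. So where $z$ is large, the geometry is close to that of the flat cylinder. We fix a small constant $b=b(k)>0$, and then $D=D(k)$ such that for small $\sigma$
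\begin{equation}\label{b small}
|G-I|+|\nabla V|+|\Rm|\leq b\qquad\text{on }\{z\geq D\}.
\end{equation}

Put $\mu=1/(100k)$ and fix $0<\kappa<\mu/8$, to be chosen in Lemma \ref{cacc lem}. A function $m(y,t)>0$ is \emph{tempered} if
$$m(y,t)\leq e^{\kappa(|y-y_1|+t_1-t)}m(y_1,t_1)\qquad\text{whenever }t\leq t_1 .$$
On $M$ we write $m$ for $m(Y,t)$.

\begin{lemma}\label{comp lem}
Let $\frac14\leq\beta\leq1$, let $m$ be tempered, and let $U$ be an open subset of $M\times(t',T]$. Let $w$ be bounded and continuous on $\overline U$. Suppose that $w\leq me^{-\beta z}$ on the parabolic boundary of $U$, and that $\Box w\leq\frac1{24}w+me^{-\beta z}$ at all points of $U$ where $w>0$. Then $w\leq Cme^{-\beta z}$ on $U$.
\end{lemma}

\begin{proof}
Fix $(y_1,t_1)$. For $t\leq t_1$ put
$$\ell=x-u(y_1,t_1)+\tfrac32(t_1-t)-\mu\Big(\sqrt{1+|Y-y_1|^2}-1\Big).$$
By \eqref{chain}, $\Box\ell\leq-1.48$, and $|\nabla\ell|^2\leq1.1$. Using also \eqref{u est}, we find
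\begin{equation}\label{barrier}
\Box e^{-\beta\ell}\geq\tfrac1{12}e^{-\beta\ell},\qquad\ell\leq z-\tfrac\mu2\big(|Y-y_1|+t_1-t\big)+\mu .
\end{equation}
In particular $me^{-\beta z}\leq2m(y_1,t_1)e^{-\beta\ell}$. The maximum principle gives $w\leq48\,m(y_1,t_1)e^{-\beta\ell}$. On the fibre over $y_1$ at time $t_1$ we have $\ell=z$.
\end{proof}

Let $\rho(\cdot,t)$ be the density of the push-forward of the volume measure under $X(\cdot,t)$.

\begin{lemma}\label{far lem}
For $1\leq t\leq T$ and $j\geq1$ we have
\begin{align*}
|\nabla^jV|+|\Rm|&\leq C\big(e^{-z/2}+t^{-1/2}\big),\\
|G-\bar G\circ X|+|\rho-4\pi/v|\circ X&\leq C\big(e^{-z/2}+\delta_0(t)+t^{-1/4}\big)\qquad\text{where }z\geq1 .
\end{align*}
The integral of $\omega$ over a suitably oriented fibre of $X$ is $2\pi+O(e^{-z/2})$.
\end{lemma}

\begin{proof}
It suffices to work on $\{z>D\}$. There we apply Lemma \ref{comp lem} with $\beta=1$ and constant $m$.

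\textit{Step 1:} By \eqref{evol} and \eqref{b small}, $\Box|\dd\omega|^2\leq\frac1{24}|\dd\omega|^2$. Initially $|\dd\omega|\leq Ce^{-2z}$. Hence $|\dd\omega|^2\leq Ce^{-z}$ for all times, and $\nabla\dd\omega$ decays exponentially by interior estimates. Since $\partial_t\dd\omega=-\dd(\dd^*\dd\omega)$, Stokes' theorem shows that the integral of $\dd\omega$ over a fibre of $Y$ does not depend on $y$ and $t$. At $t=0$ it is $2\pi$. This proves the last assertion.

\textit{Step 2:} On $\{z>D\}$ the forms $V^\alpha$ are an almost orthonormal basis. The Koszul formula and the Ricci identity give
$$|\nabla V|\leq C(|\nabla G|+|\dd\omega|),\qquad|\Rm|\leq C|\nabla^2V| .$$
For small $b$, we deduce from \eqref{evol} that
\begin{align*}
\Box|G-I|^2&\leq-2|\nabla G|^2+Cb|\nabla V|^2\leq-c|\nabla V|^2+Ce^{-z},\\
\Box|\nabla V|^2&\leq-2|\nabla^2V|^2+C|\nabla^2V||\nabla V|^2 .
\end{align*}
So $f=(b+|G-I|^2)|\nabla V|^2$ satisfies
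$$\Box f\leq-2b|\nabla^2V|^2+Cb|\nabla^2V||\nabla V|^2-c|\nabla V|^4+Ce^{-z}\leq-f^2+Ce^{-z}.$$
In these inequalities only the coefficients of $e^{-z}$ depend on $b$ and $D$. Lemma \ref{comp lem}, applied to $f-(1+t)^{-1}$, gives $|\nabla V|^2\leq C(e^{-z}+t^{-1})$. Higher derivatives are bounded by interior estimates.

\textit{Step 3:} Let $N=G-\bar G\circ X$. By \eqref{evol} and \eqref{chain},
$$\Box|N|^2\leq-|\nabla G|^2+C|Dv|^2+C|N|\big(|\nabla V|^2+|Dv|^2+|D^2v|\big)\leq Ce^{-z}+C(1+x)^{-3/2}.$$
For $r\geq1$ consider
\begin{equation}\label{psi}
\psi_r=e^{-(x-t/2-r)/4},\qquad\text{for which}\quad\Box\psi_r\geq\tfrac1{20}\psi_r .
\end{equation}
We have $(1+x)^{-3/2}\leq r^{-3/2}+\psi_r$. So Lemma \ref{comp lem} gives
$$|N|^2-2\delta_0(r)^2-Ctr^{-3/2}-C\psi_r\leq Ce^{-z}.$$
At a given time $t$ we choose $r=t$, so that $\psi_r\leq e^{-t/16}$. This proves the estimate for $G$.

Finally, $V^1\wedge\cdots\wedge V^{k+2}$ is $\sqrt{\det G}$ times the volume form. So $\rho$ is the integral of $(\det G)^{-1/2}\omega$ over the fibre of $X$, and the estimate for $\rho$ follows from Step 1.
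\end{proof}

\section{Ancient Limits}\label{limit sec}
On the soliton we have $z=\bar x-2t$. We write $\dd A_\Sigma$ for the area form of the cigar.

\begin{lemma}\label{liouville lem}
Let $h$ be a two-tensor which solves $\Box h=2\Rm(h)$ on $(M,\bar g(t))_{t\leq0}$ and satisfies $|h|\leq C'e^{-z/4+\kappa(|y|+|t|)}$ for some $C'$. Then $h=R\,(fg_\Sigma+\tilde f\,\dd A_\Sigma)$, where $f(y,t)$ and $\tilde f(y,t)$ solve the heat equation on $\R^k\times(-\infty,0]$.
\end{lemma}

\begin{proof}
First let $w\geq0$ obey the same bound as $|h|$, with $\Box w\leq0$ where $w>0$. For every $\ep'>0$, the function $w-\ep'e^{-\ell/4}$ is negative for large $|y|+|t|$ by \eqref{barrier}. By the maximum principle it is nonpositive everywhere. So $w=0$.

The equation for $h$ decouples. The components which involve $\R^k$ satisfy $\Box h=0$, and the trace-free symmetric part along $\Sigma$ satisfies $\Box h=-Rh$. These parts vanish by the first paragraph. Each of the coefficients $\phi$ of $g_\Sigma$ and $\dd A_\Sigma$ satisfies $\Box\phi=R\phi$. Let $\dd^\Sigma$ be the differential along $\Sigma$. By \eqref{model},
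$$\Box(\dd^\Sigma\phi)=R\,\dd^\Sigma\phi-2R\phi\,\dd\bar x,\qquad\Box(2\phi\,\dd\bar x)=2R\phi\,\dd\bar x-R\,\dd^\Sigma\phi .$$
So the form $\dd^\Sigma\phi+2\phi\,\dd\bar x=R\,\dd^\Sigma(\phi/R)$ is annihilated by $\Box$. It has the required decay by interior estimates, and hence vanishes. Thus $\phi/R$ depends only on $(y,t)$. It solves the heat equation because $\Box R=R^2$.
\end{proof}

We will use that a complete, noncompact, nonflat ancient Ricci flow of bounded curvature on a surface is a cigar of some scale \cite{Chu,DS}.

\begin{lemma}\label{limit lem}
Fix a small $\sigma$. Consider flows which are $\sigma$-standard on $[0,T_j]$, where $T_j\to\infty$, and an ancient limit of these flows and their frames, based at points $(p_j,T_j)$.
\begin{enumerate}
\item If $z(p_j,T_j)\to\infty$, the limit is the flat cylinder $\R^{k+1}\times\R/2\pi\mathbb Z$ with its coordinate frame.
\item If $z(p_j,T_j)$ stays bounded, the limit is diffeomorphic to $\R^{k+2}$. If it is the product of $\R^k$ and a flow on a surface, it is isometric to $\bar g(t)$. If $\nabla^2Y=0$ in the limit, then flow and frame are isometric to $(\bar g(t),\bar V)$.
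\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), Lemma \ref{far lem} shows that the limit frame is parallel and orthonormal, and that the fibres of $X$ are circles of length $2\pi$.

In case (2), $X-X(p_j,T_j)$ and $z$ converge along a subsequence, and the proof of Lemma \ref{structure lem} applies to the limit. There
$$|\nabla V|+|G-I|\leq Ce^{-z/2},$$
and the periods of $\omega$ tend to $2\pi$ as $z\to\infty$.

Suppose that the limit splits. The surface is a nonflat plane, so it is a cigar $\lambda^2g_\Sigma$. The maximal scalar curvature is close to $4$, so $\lambda$ is close to $1$. Since $R\geq3$ at the tips, they lie at bounded distance from the axis of the product. The distance from this axis is therefore at most $\frac65z+C$, and Lemma \ref{liouville lem} applies to each $\nabla V^\alpha$ after rescaling. The functions $f$ and $\tilde f$ are bounded and ancient, hence constant.

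It follows that $V$ is obtained from $(\dd y,\lambda\,\dd\bar x,\lambda\bar\omega)$ by a constant matrix. This matrix is orthogonal because $G\to I$ as $z\to\infty$. The forms $\dd Y^i$ and $\dd x$ are closed, so they have no $\bar\omega$-component. Hence $\omega=\pm\lambda\bar\omega$, and the periods give $\lambda=1$.

If $\nabla^2Y=0$, the limit splits and we may take $y=Y$. Then $\dd x=\dd\bar x$, because $x$ is bounded below on the fibres. A reflection of the cigar corrects the sign of $\omega$.
\end{proof}

The flat cylinder is itself a pointed limit of the soliton. So an argument by contradiction gives

\begin{corollary}\label{standard cor}
Fix a small $\sigma$. For every $\sigma'>0$ there are $\eta>0$ and $T_1$ with the following property. If the flow is $\sigma$-standard on $[0,T]$, $T\geq T_1$, and $|\nabla^2Y|\leq\eta$ on $M\times[T/2,T]$, then it is $\sigma'$-standard at time $T$.
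\end{corollary}

\section{Motion of the Front}\label{front sec}
Let the flow be $\sigma$-standard on $[0,T]$, with $\sigma$ small and $T$ large. We put
\begin{equation}\label{window}
t_0=\sqrt T,\qquad L=\log t_0,\qquad\delta=\delta_0(t_0)+t_0^{-1/6},
\end{equation}
and work on the time interval $[t_0,T]$.

For a unit vector $\nu$ near $\ee$, we may compose $X$ with the rotation in the plane of $\nu$ and $\ee$ which takes $\nu$ to $\ee$, and transform $v$ accordingly. We call the result the \emph{$\nu$-frame}. It is $\sigma'$-standard, where $\sigma'\to0$ as $\sigma\to0$ and $\nu\to\ee$. Its last coordinate is bounded below on each fibre, since the front is a graph of small slope. Hence Lemmas \ref{structure lem} and \ref{comp lem} hold in the $\nu$-frame. The function $z$ changes by a factor close to $1$, and we increase $D$ so that \eqref{b small} persists.

All statements of this section hold in every such frame, with uniform constants. We write $o(1)$ for quantities which tend to zero uniformly as $\sigma\to0$, $\nu\to\ee$ and $T\to\infty$. By Lemma \ref{far lem},
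\begin{equation}\label{far}
\begin{split}
|\nabla^jV|+|\Rm|&\leq C\big(e^{-z/3}+t_0^{-1/2}\big),\\
|G-\bar G\circ X|+|\rho-4\pi/v|\circ X&\leq C\big(e^{-z/3}+\delta\big)\qquad(z\geq1).
\end{split}
\end{equation}
For $z\geq L-5$, the right hand sides are at most $Ct_0^{-1/3}$ and $C\delta$, respectively. Admissibility gives $(\delta+|v-2|)L=o(1)$ and $L|Dv|\leq C\delta$ on the image of $X$.

We write $A=(A^1,\ldots,A^k)=\nabla^2Y$ and $H^{ij}=\langle\nabla Y^i,\nabla Y^j\rangle$. Latin indices run from $1$ to $k$, and repeated ones are summed.

Fix an even function $\zeta\in C_c^\infty(B_1)$ on $\R^k$ with $\zeta\geq0$ and $\int\zeta=1$. Fix a smooth non-increasing $\chi\colon\R\to[0,1]$ with $\chi=0$ on $[1,\infty)$ and $\chi(r)+\chi(-r)=1$. For $|h-u(y,t)|\leq1$ define
$$F(y,h,t)=\int_M\zeta(Y-y)\,\chi(x-h-L).$$
Integrals over $M$ are taken with respect to $g(t)$. Subscripts on $F$ and $\zeta$ denote partial derivatives. On the support of $\zeta\chi'$ we have $\rho=4\pi/v(y,h)+O(\delta)$. Therefore
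\begin{equation}\label{F der}
F_h=\frac{4\pi}{v(y,h)}+O(\delta),\qquad F_{hh}=O(\delta),\qquad F_{hi}=O(\delta).
\end{equation}
Using the charts for bounded $z$ and \eqref{far} for large $z$, we also get
$$F(y,u(y,t),t)=2\pi L+o(1),\qquad F_{ij}=O(1).$$
Hence the equation $F(y,a(y,t),t)=2\pi L$ defines a smooth function $a$, and
\begin{equation}\label{a u}
a=u+o(1).
\end{equation}

The vector fields $W_i=(H^{-1})_{ij}\nabla Y^j$ satisfy $W_i(Y^j)=\delta_i^j$ and $|\Div W_i|\leq C|A|$. On the support of $\zeta\chi'$ we have $W_i(x)=O(\delta)$. Integrating by parts in $F_i=-\int_MW_i(\zeta(Y-y))\,\chi$, we obtain
\begin{equation}\label{grad a}
F_h\,\partial_ia=-\int_M\zeta\chi\Div W_i+O(\delta).
\end{equation}
So $A$ controls $\nabla a$, and $\nabla a$ is bounded. For the converse we introduce the tempered function
$$\E(y,t)=\delta+e^{-\kappa(t-t_0)}+\int_{t_0}^t\!\int_{\R^k}e^{-\kappa(|y-y'|+t-t')}|\nabla a|^2(y',t')\,\dd y'\,\dd t' .$$

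\begin{lemma}\label{cacc lem}
The following hold on $\{z\leq L+5\}$ for $t_0\leq t\leq T$.
\begin{enumerate}
\item If $m\geq\delta+e^{-\kappa(t-t_0)}$ is tempered and $|A|^2\leq m$ on $\{z\leq D\}$, then $|A|^2\leq Cme^{-z/2}$.
\item We have $|A|^2\leq C\E e^{-z/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{comp lem} to $|A|^2$ on $\{D<z<L+5\}$. By \eqref{far}, $|A|^2\leq Ce^{-z/2}$ at $t=t_0$. On $\{z=L+5\}$ we have $|A|^2\leq Ct_0^{-2/3}\leq C\delta e^{-z/2}$.

For (2), it suffices by (1) to bound $S=\sup_{\{z\leq D\}}|A|^2/\E$. Suppose that $S\to\infty$ along a sequence with $\sigma\to0$, $\nu\to\ee$ and $T\to\infty$. Choose $(p,t)$ with $z\leq D$ and $|A|^2\geq\frac12S\E_*$, where $\E_*=\E(Y(p,t),t)$. As $A$ is bounded, $\E_*\to0$ and so $t-t_0\to\infty$. The flows and frames based at $(p,t)$ converge to those of the soliton.

By (1) and interior estimates, a subsequence of $A/\sqrt{S\E_*}$ converges to a nonzero limit to which Lemma \ref{liouville lem} applies. This limit is $Rfg_\Sigma$, where $f$ is an $\R^k$-valued ancient solution of the heat equation and
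$$0<\|f\|:=\sup e^{-\kappa(|y|+|t|)}|f|<\infty .$$
The functions $\Div W_i/\sqrt{S\E_*}$ converge to $2Rf^i$. We have $\int_\Sigma R=4\pi$ and $\delta/\sqrt{S\E_*}\to0$. So \eqref{grad a} and dominated convergence show that $\nabla a/\sqrt{S\E_*}\to-4\,\zeta*f$.

On the other hand, by the definition of $\E$, the integral of $|\nabla a|^2/\E_*$ over any fixed backward neighborhood stays bounded. Hence $\zeta*f=0$. The gradient estimate for the heat equation on cylinders of radius $\kappa^{-1/2}$ gives $\|\nabla f\|\leq C\sqrt\kappa\,\|f\|$, with $C$ independent of $\kappa$. Thus $\|f\|=\|f-\zeta*f\|\leq C\sqrt\kappa\,\|f\|$. We fix $\kappa=\kappa(k)$ so small that this is a contradiction.
\end{proof}

\begin{theorem}\label{front thm}
On $\R^k\times[t_0+2,T]$ we have
$$|\partial_ta-\Delta a-v(y,a)|\leq C\E .$$
\end{theorem}

\begin{proof}
\textit{Step 1: $H$ is constant up to quadratic errors.} By \eqref{evol}, Lemma \ref{cacc lem} and interior estimates,
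$$\Box|\nabla H|\leq C|A||\nabla A|\leq C\E e^{-z/2}\qquad\text{on }\{z<L+4,\ t>t_0+1\}.$$
By \eqref{far}, $|\nabla H|\leq Ct_0^{-1/3}$ for $z=L+4$, and $|\nabla H|\leq C\E e^{-z/4}$ for $t=t_0+1$. We apply Lemma \ref{comp lem} to $|\nabla H|-Ct_0^{-1/3}$, and then interior estimates. For $z\leq L+3$ and $t\geq t_0+2$ this gives
$$Q:=|A|^2+|\nabla H|+|\nabla^2H|\leq C\big(\E e^{-z/4}+t_0^{-1/3}\big).$$

Now fix $(y,h,t)$. The function $\phi=\zeta(Y-y)\chi(x-h-L)$ is supported in $U=\{|Y-y|\leq1,\ z\leq L+3\}$. Let $H_\infty=I+O(\delta)$ be the value of $H$ at a point of $U$ with $z=L$. Integration of $\nabla H$ gives $|H-H_\infty|\leq C(\E e^{-z/4}+Lt_0^{-1/3})$ on $U$. As $L^2t_0^{-1/3}\leq C\delta$, we conclude that
\begin{equation}\label{quadratic}
\int_U\big(Q+|H-H_\infty|\big)\leq C\E(y,t),\qquad\int_U\big(|\Rm|+|A|\big)\leq C .
\end{equation}
Below, $\approx$ means equality up to $O(\E(y,t))$. On the support of $\zeta\chi'$, the Gram matrix of $(\dd Y,\dd x)$ is $I+O(\delta)$.

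\textit{Step 2: the time derivative.} By \eqref{chain}, \eqref{F der} and \eqref{quadratic},
\begin{equation}\label{Ft}
F_t=\int_M(\Box\phi-R\phi)\approx-H_\infty^{ij}F_{ij}-F_{hh}-\int_MR\phi\approx-F_{ii}-\int_MR\phi .
\end{equation}

\textit{Step 3: the scalar curvature.} Let $K$ be the Gauss curvature of the fibres of $Y$, and let $e_1,\ldots,e_k$ be an orthonormal basis of their normal space. The second fundamental form of the fibres is $O(|A|)$. So the Gauss equation reads
$$R=2K+2\Ric(e_i,e_i)-\Rm(e_i,e_j,e_i,e_j)+O(|A|^2).$$
We have
$$2A^l(\nabla Y^i,\nabla Y^j)=\nabla Y^i(H^{jl})+\nabla Y^j(H^{il})-\nabla Y^l(H^{ij}).$$
Differentiating, we find $(\nabla A^l)(\nabla Y^i,\nabla Y^j)=O(Q)$. By the Ricci identity, all components of $\Rm$ with four normal arguments are then $O(Q)$. In view of \eqref{quadratic},
$$\int_MR\phi\approx2\int_MK\phi\,\sqrt{\det H}+2\int_M\Ric(\nabla Y^i,\nabla Y^i)\,\phi .$$

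On the support of $\zeta\chi'$, the level circles of $x$ in a fibre have geodesic curvature $O(|\nabla V|)=O(\delta)$. They bound discs. By the coarea formula and the Gauss--Bonnet theorem, $\int_MK\phi\sqrt{\det H}\approx2\pi$.

The Bochner formula gives $\Ric(\nabla Y^i,\nabla Y^i)=-\langle\nabla\Delta Y^i,\nabla Y^i\rangle+O(Q)$. We integrate by parts twice and get
$$\int_M\Ric(\nabla Y^i,\nabla Y^i)\,\phi\approx\int_M\Delta Y^i\,H^{ij}\zeta_j\chi\approx-\int_MH^{il}H^{ij}\zeta_{jl}\chi\approx-F_{ii}.$$
Thus $\int_MR\phi\approx4\pi-2F_{ii}$, and \eqref{Ft} becomes $F_t-F_{ii}\approx-4\pi$.

\textit{Step 4:} Differentiation of $F(y,a,t)=2\pi L$ yields
$$F_h\,(\partial_ta-\Delta a)=-(F_t-F_{ii})+2F_{hi}\,\partial_ia+F_{hh}|\nabla a|^2 .$$
The claim follows from \eqref{F der}.
\end{proof}

\section{Integral Estimates}\label{int sec}
We keep the assumptions of Section \ref{front sec}. From now on $Y$ and $a$ refer to the original frame, and $a^\nu$, $\E^\nu$ to the $\nu$-frame. We assume in addition that for some small $\eta>0$
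\begin{equation}\label{eta}
|\nabla^2Y|\leq\eta\quad\text{on }M\times[t_0,T],\qquad\delta+\sup_{\{x\geq t_0\}}|v-2|\leq\eta^2 .
\end{equation}

Lemma \ref{cacc lem} (1), with $m=\eta^2+e^{-\kappa(t-t_0)}$, and \eqref{grad a} give $|\nabla a|\leq C\sqrt m$. So there is $\Lambda_0=\Lambda_0(k)$ with $|\nabla a|\leq\Lambda_0\eta$ for $t\geq2t_0$. We only use directions with $|\nu-\ee|\leq\Lambda_0\eta$. In the corresponding frames $|A|\leq C\eta$, because $\nabla^2x$ is bounded. The same argument then gives $\Lambda=\Lambda(k)$ such that
\begin{equation}\label{lip}
|\nabla a^\nu|\leq\tfrac12\Lambda\eta,\qquad\E^\nu\leq C\eta^2\qquad\text{for }2t_0\leq t\leq T .
\end{equation}

\begin{theorem}\label{mon thm}
Let $2t_0\leq t_1<t_2\leq T$ and $\tau=t_2-t_1\geq\eta^{-1}$. Let $v_1$ be a constant with $|v_1-2|\leq\eta^2$, and suppose that in the $\nu$-frame
$$|v(y,a^\nu(y,t))-v_1|\leq C\delta\,(1+|y|/\tau)\qquad\text{for }t_1\leq t\leq t_2 .$$
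Then both functions $q=\pm(a^\nu-v_1t)$ satisfy
$$q(0,t_2)\leq\sup_{|y|\leq C\eta\tau}\Big(q(y,t_1)-\frac{c|y|^2}\tau\Big)+E_1(\tau),$$
where $E_1(\tau)=C\big(\delta\tau+\log(2+\eta^2\tau)\big)$.
\end{theorem}

\begin{proof}
Let $\lambda\geq1$ be a constant depending only on $k$, to be chosen below. Put
$$\Phi(y,t)=\begin{cases}\dfrac{|y|^2}{2\lambda(t_2-t)}&\text{if }|y|<\lambda\Lambda\eta\,(t_2-t),\\[2mm]\Lambda\eta|y|-\frac12\lambda\Lambda^2\eta^2(t_2-t)&\text{otherwise.}\end{cases}$$
Then $\partial_t\Phi=\frac\lambda2|\nabla\Phi|^2$ and $|\nabla\Phi|\leq\Lambda\eta$. We consider
$$I(t)=\int_{\R^k}w\,\dd y,\qquad w=\exp\big(\lambda(q-\Phi)-C_1\delta\,(t-t_1)\big).$$
By \eqref{lip}, $w$ decays exponentially in $y$. We use Theorem \ref{front thm} and integrate by parts. Since
$$-\lambda\nabla q\cdot(\nabla q-\nabla\Phi)-\partial_t\Phi\leq-\tfrac\lambda2|\nabla q|^2,$$
we obtain
$$I'\leq\lambda\int w\Big(-\tfrac\lambda2|\nabla q|^2+C\E^\nu+C\delta\,(1+|y|/\tau)\Big)-C_1\delta I .$$

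For $|y|\geq r_*:=\max\{\lambda\Lambda\eta\tau,\,4k/(\lambda\Lambda\eta)\}$, the radial derivative of $\log(w|y|^{k-1})$ is at most $-\lambda\Lambda\eta/4$. If $\lambda\eta$ is small, it follows that
$$\int|y|\,w\leq\Big(r_*+\frac4{\lambda\Lambda\eta}\Big)I\leq C\tau I .$$
By \eqref{lip},
$$\E^\nu(y,t)\leq\delta+C\eta^2e^{-\kappa(t-t_1)}+\int_{t_1}^t\!\int e^{-\kappa(|y-y'|+t-t')}|\nabla q|^2(y',t')\,\dd y'\,\dd t' .$$
So all terms containing $\delta$ are absorbed if $C_1=C_1(\lambda,k)$ is large.

It remains to treat the double integral. We have $|\partial_tq-\Delta q|\leq C\eta^2$ and $|\nabla q|\leq C\eta$. Duhamel's formula gives $|q(y,t)-q(y,t')|\leq C\eta(1+|t-t'|)$. If $\lambda\eta$ is small, this implies
$$w(y,t)\leq2e^{\kappa(|y-y'|+t-t')/2}\,w(y',t')\qquad\text{for }t_1\leq t'\leq t .$$
We integrate in time and exchange the order of integration. With $C_2$ independent of $\lambda$, the result is
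$$I(t)-I(t_1)\leq\lambda\Big(C_2-\frac\lambda2\Big)\int_{t_1}^t\!\int w|\nabla q|^2+C\lambda\eta^2\sup_{[t_1,t]}I .$$
Choose $\lambda\geq2C_2$, and then $\eta$ small. We conclude that
\begin{equation}\label{monotone}
I(t_2)\leq2I(t_1).
\end{equation}

By \eqref{lip}, $I(t_2)\geq c\,\eta^{-k}e^{\lambda q(0,t_2)-C_1\delta\tau}$. At time $t_1$,
$$I(t_1)\leq e^{\lambda\sup(q-\frac34\Phi)}\int e^{-\lambda\Phi/4}\leq C\big(\tau^{k/2}+\eta^{-k}\big)e^{\lambda\sup(q-\frac34\Phi)} .$$
The function $q-\frac34\Phi$ decreases radially for $|y|\geq\lambda\Lambda\eta\tau$. So its supremum is attained where $\Phi=|y|^2/(2\lambda\tau)$. Taking logarithms in \eqref{monotone} finishes the proof.
\end{proof}

Let $\Gamma_t\subset\R^{k+1}$ be the graph of $a(\cdot,t)$. Points above it are \emph{ahead}, and the other points are \emph{behind}. By \eqref{a u}, each graph of $a^\nu(\cdot,t)$, rotated back, has Hausdorff distance $o(1)$ from the front, and hence from $\Gamma_t$. We can now prove the Huygens principle.

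\begin{theorem}\label{huygens thm}
Let $2t_0\leq t<t+\tau\leq T$, where $\tau\geq\eta^{-2}$ and $\tau\sup_{\{x\geq t_0\}}|Dv|\leq\delta$. Put $E(\tau)=C\big(\delta\tau+\log^2(2+\eta^2\tau)\big)$.
\begin{enumerate}
\item If $P\in\Gamma_t$, the ball of radius $v(P)\tau-E(\tau)$ about $P$ is behind $\Gamma_{t+\tau}$.
\item If $P\in\Gamma_{t+\tau}$, then $\dist(P,\Gamma_t)\leq v(P)\tau+E(\tau)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $v_1=v(P)$.

\textit{Step 1:} Let $[t',t'+\tau']\subset[t,t+\tau]$. Let $B_r(Z)$ be a ball disjoint from $\Gamma_{t'}$, with $|Z-P|+r\leq C\tau$ and $\eta^{-1}\leq\tau'\leq c_0r$. We claim that for small $c_0=c_0(k)$ the point $Z$ lies on the same side of $\Gamma_{t'+\tau'}$, and
\begin{equation}\label{one step}
r':=\dist(Z,\Gamma_{t'+\tau'})\geq r\mp v_1\tau'-E_1(\tau').
\end{equation}
The upper sign applies if $Z$ is ahead, and the lower sign if $Z$ is behind.

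By \eqref{u est} and \eqref{a u}, the function $a$ increases by an amount between $\tau'$ and $3\tau'$. This proves the first claim. Let $\nu$ be the upward normal of $\Gamma_{t'+\tau'}$ at a point closest to $Z$. Then $|\nu-\ee|\leq\Lambda_0\eta$. In the $\nu$-frame with origin at $Z$ we have
$$\pm a^\nu(0,t'+\tau')\geq-r'-1,\qquad\pm a^\nu(y,t')\leq-r+1+\frac{2|y|^2}r\quad\text{for }|y|\leq\frac r2 .$$
Theorem \ref{mon thm} applies because of the bound on $|Dv|$. For small $c_0$, its term $c|y|^2/\tau'$ dominates $2|y|^2/r$. This gives \eqref{one step}, with a larger constant in $E_1$.

\textit{Step 2:} Choose $0=s_0<\cdots<s_J=\tau$ such that the numbers $\eta^{-2}+s_i$ form a geometric progression with ratio between $1+c_0/4$ and $1+c_0/2$. Then $J\leq C\log(2+\eta^2\tau)$. For small $\eta$, the lengths $\tau_i=s_{i+1}-s_i$ satisfy
$$\tau_i\geq\eta^{-1},\qquad E_1(\tau_i)\leq\tfrac12\tau_i,\qquad E':=\sum_iE_1(\tau_i)\leq C\big(\delta\tau+\log^2(2+\eta^2\tau)\big).$$
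Since $|\nabla a|\leq\Lambda_0\eta$, moving a point vertically away from $\Gamma_t$ by $\eta^{-2}$ increases its distance from $\Gamma_t$ by at least $\eta^{-2}-\Lambda_0^2$.

For (1), let $Z=P-\eta^{-2}\ee$ and apply \eqref{one step} on the intervals $[t+s_i,t+s_{i+1}]$. By induction the radius at time $t+s_i$ is at least $\frac12\eta^{-2}+s_i$, so each step is allowed. At the end, the ball of radius $\eta^{-2}-\Lambda_0^2+v_1\tau-E'$ about $Z$ is behind. It contains the ball in (1).

For (2), note that $P$ is ahead of $\Gamma_t$. Suppose that $\dist(P,\Gamma_t)>v_1\tau+E'+\Lambda_0^2+1$, and let $Z=P+\eta^{-2}\ee$. The ball of radius $\eta^{-2}+v_1\tau+E'+1$ about $Z$ is ahead of $\Gamma_t$. Apply \eqref{one step} with the steps $\tau_{J-1},\ldots,\tau_0$, in this order. The radius at time $t+\tau-s_i$ is at least $\eta^{-2}+s_i+1$. For $i=0$ this contradicts $P\in\Gamma_{t+\tau}$.
\end{proof}

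\section{Convergence to the Soliton}\label{conv sec}
In this section $v\equiv2$. The next lemma is the place where the rate $(\log)^{-2}$ enters.

\begin{lemma}\label{osc lem}
In the situation of Section \ref{int sec}, let $\delta\log^2T\leq\gamma\eta^2$ with $\gamma\leq1$. Let $2\leq N\leq\eta\sqrt{T/8}$. Then
$$|a(y,T)-a(y',T)|\leq C\big(\gamma N^2+\log^2N\big)\qquad\text{for }|y-y'|\leq N/\eta .$$
\end{lemma}

\begin{proof}
Put $\tau_j=2^{j-1}N^2\eta^{-2}$ and $T_j=T-\tau_1-\cdots-\tau_j$. Let $J$ be maximal with $T_J\geq T/2$. Then $\tau_J\geq T/8$ and $J\leq C\log T$. Starting from $P_0=(y,a(y,T))$, Theorem \ref{huygens thm} gives points $P_j\in\Gamma_{T_j}$ with
$$|P_{j-1}-P_j|\leq2\tau_j+E(\tau_j),\qquad|P_{j-1}-P_{j+1}|\geq6\tau_j-E(3\tau_j).$$
Let $\xi_j=(P_{j-1}-P_j)/(2\tau_j)$ and $\ep_j=E(\tau_j)/\tau_j$. Then $|\xi_j|\leq1+\ep_j$ and $|\xi_j+2\xi_{j+1}|\geq3-C\ep_j$. The identity
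$$|\xi_j+2\xi_{j+1}|^2+2|\xi_j-\xi_{j+1}|^2=3|\xi_j|^2+6|\xi_{j+1}|^2$$
shows that $|\xi_j-\xi_{j+1}|\leq C\sqrt{\ep_j}$.

We have $|a(\cdot,2t_0)|\leq Ct_0$ and $\delta\geq T^{-1/12}$. Theorem \ref{huygens thm}, applied from time $2t_0$ on, therefore gives $|a-2t|\leq C\delta T$ for $T/2\leq t\leq T$. So $\xi_J\cdot\ee\geq1-C\delta$ and $|\xi_J|\leq1+C\delta$, whence $|\xi_J-\ee|\leq C\sqrt\delta$. Summing over the scales, we get
$$|\xi_1-\ee|\leq CJ\sqrt\delta+C\eta\sum_{j\geq1}\frac{\log(2+2^jN^2)}{2^{j/2}N}\leq C\eta\Big(\sqrt\gamma+\frac{\log N}N\Big).$$

Write $P_1=(y_1,x_1)$. Then $a(y,T)\leq x_1+2\tau_1+E(\tau_1)$. By Theorem \ref{huygens thm} (1),
$$a(y',T)\geq x_1+2\tau_1-E(\tau_1)-|y'-y_1|^2/\tau_1 .$$
The claim follows, since $|y'-y_1|\leq N/\eta+2\tau_1|\xi_1-\ee|$.
\end{proof}

\begin{theorem}\label{improve thm}
There are $\sigma_0,\eta_0,\gamma>0$, depending only on $k$, with the following property. Let the flow be $\sigma_0$-standard on $[0,T]$, $T\geq3$, and let $\eta\leq\eta_0$. Suppose that $|\nabla^2Y|\leq\eta$ on $M\times[\sqrt T,T]$ and that $\delta\log^2T\leq\gamma\eta^2$, with $\delta$ as in \eqref{window}. Then $|\nabla^2Y|\leq\eta/2$ at time $T$.
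\end{theorem}

\begin{proof}
Otherwise there are counterexamples with $\sigma,\eta,\gamma\to0$ and points $p$ with $|\nabla^2Y|(p,T)>\eta/2$. Since $T^{-1/12}\leq\delta\leq\gamma\eta^2$, we have $\eta^2T\to\infty$. By \eqref{far}, $z(p,T)\leq L$. We translate $\R^{k+1}$ so that $Y(p,T)=0$ and $a(0,T)=0$. Lemma \ref{cacc lem} gives $\E(0,T)\geq c\eta^2$.

\textit{Step 1:} Consider the rescaled functions
$$a(y/\eta,\,T+t/\eta^2)-2t/\eta^2,\qquad t\leq0 .$$
By \eqref{lip} and Theorem \ref{front thm}, their gradients are bounded by $\Lambda_0$, and $\partial_t-\Delta$ applied to them is bounded. A subsequence converges to a function $\hat a$ on $\R^k\times(-\infty,0]$. The convergence is locally uniform for the functions and their gradients, and weak in the local parabolic Sobolev spaces of second order.

The kernel in the definition of $\E$ concentrates under this rescaling. So $\E/\eta^2$ converges locally uniformly to a fixed positive multiple of $|\nabla\hat a|^2$. Therefore $\nabla\hat a(0,0)\neq0$, and
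\begin{equation}\label{limit ineq}
|\partial_t\hat a-\Delta\hat a|\leq C|\nabla\hat a|^2\qquad\text{almost everywhere.}
\end{equation}

\textit{Step 2:} Let $\xi\in\R^k$ with $|\xi|\leq\Lambda_0$, and put $\nu=(-\eta\xi,1)/\sqrt{1+\eta^2|\xi|^2}$. For bounded $y$, $t$ and $h$, the point $(y/\eta,\,2t/\eta^2+h)$ has the coordinates
$$\Big(\eta^{-1}\big(y+2t\xi+o(1)\big),\ 2t/\eta^2+h-\xi\cdot y-|\xi|^2t+o(1)\Big)$$
in the $\nu$-frame. By \eqref{a u}, the rescalings of $a^\nu$ thus converge to the function $\hat a^\xi$ given by
$$\hat a^\xi(y+2t\xi,t)=\hat a(y,t)-\xi\cdot y-|\xi|^2t .$$
By the argument of Step 1, $\hat a^\xi$ also satisfies \eqref{limit ineq}. In terms of $\hat a$, this implies
$$\big|\partial_t\hat a-\Delta\hat a-|\nabla\hat a|^2\big|\leq C|\nabla\hat a-\xi|^2\qquad\text{almost everywhere.}$$
We let $\xi$ run through a countable dense set and obtain $\partial_t\hat a=\Delta\hat a+|\nabla\hat a|^2$.

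\textit{Step 3:} The function $e^{\hat a}$ is a positive ancient solution of the heat equation with at most exponential growth. Represent it at time $0$ by its values at time $-\tau$. H\"older's inequality then shows that $\hat a(y,0)+|y|^2/(4\tau)$ is convex. As $\tau$ is arbitrary, $\hat a(\cdot,0)$ is convex. By Lemma \ref{osc lem} and $\gamma\to0$, we have $|\hat a(y,0)|\leq C\log^2(2+|y|)$. So $\hat a(\cdot,0)$ is constant. This contradicts $\nabla\hat a(0,0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm exist}]
By Lemma \ref{reduce lem} we may assume that $(g_0,2,\delta_0)$ is $\ep$-admissible. We may also assume that $\sigma\leq\sigma_0$. Take $\eta\leq\eta_0$ and $T_1$ from Corollary \ref{standard cor} with $\sigma'=\sigma/2$. We have
$$\delta\log^2T\leq C\ep+T^{-1/12}\log^2T .$$
After increasing $T_1$ and for small $\ep$, this is at most $\gamma\eta^2$ for all $T\geq T_1$. By the last remark of Section \ref{short sec}, we can take $\ep$ so small that on $[0,T_1]$ the flow is $\sigma/2$-standard with $|\nabla^2Y|\leq\eta/2$.

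Suppose that the flow is $\sigma$-standard with $|\nabla^2Y|\leq\eta$ on $[0,T]$, where $T\geq T_1$. By Corollary \ref{standard cor} and Theorem \ref{improve thm}, it is $\sigma/2$-standard with $|\nabla^2Y|\leq\eta/2$ at time $T$. All derivatives of $\Rm$ and $V$ are uniformly bounded. So the flow and the weaker bounds extend to an additional time interval whose length does not depend on $T$. Hence the flow is immortal, and for all times it is $\sigma$-standard with $|\nabla^2Y|\leq\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm conv}]
We use the previous proof with $\sigma=\sigma_0$. By Lemma \ref{reduce lem}, $\delta\log^2T\to0$ as $T\to\infty$. Let $\eta_\infty=\limsup_{t\to\infty}\sup_M|\nabla^2Y|\leq\eta_0/2$. If $\eta_\infty>0$, Theorem \ref{improve thm} with $\eta=\frac32\eta_\infty$ gives $\eta_\infty\leq\frac34\eta_\infty$. So $\eta_\infty=0$. By Corollary \ref{standard cor}, the flow is $\sigma(t)$-standard with $\sigma(t)\to0$.

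At a fixed point $p$, \eqref{model} and \eqref{u est} now give
$$\partial_tz=\Delta x-\partial_tu-\partial_iu\,\Delta Y^i=2e^{-2z}-2+o(1)\qquad\text{as }t\to\infty .$$
Thus $z(p,t)\to0$, and the limiting base point lies on the axis.
\end{proof}

\section{Formation of Flying Wings}\label{wing sec}
\begin{proof}[Proof of Theorem \ref{thm sharp}]
\textit{Step 1: a spiral ray.} Let $\vartheta_0=c\sqrt\ep$ with $c$ small, let $T$ be large, and put $\alpha=\vartheta_0/\log T$ and $r_1=T^{0.95}$. In the $(y^1,x)$-plane we use the polar coordinates $y^1=r\sin\phi$, $x=T-r\cos\phi$.

Fix a smooth function $\Theta\colon\R\to[0,1]$ with $\Theta=1$ on $(-\infty,0.95]$ and $\Theta=0$ on $[0.99,\infty)$. Put $\vartheta(r)=\vartheta_0\,\Theta(\log r/\log T)$. A dot denotes $r\partial_r$. All such derivatives of $\vartheta$ are $O(\alpha)$. Fix $\beta\in C_c^\infty(-1,1)$ with $\beta(0)=0$ and $\beta'(0)=1$, and define
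$$S_0=r\Big(1+\frac{\alpha\dot\vartheta}{1+\dot\vartheta^2}\,\beta\Big(\frac{\phi-\vartheta}\alpha\Big)\Big).$$
Then $S_0=r$ unless $r_1<r<T^{0.99}$. We have $\partial_rS_0=1+O(\alpha^2)$ and $r^{-1}\partial_\phi S_0=O(\alpha)$. So $|DS_0|=1+O(\alpha^2)$, and one more differentiation shows that $|DS_0|$ has Lipschitz constant at most $C/r_1$. On the curve $\phi=\vartheta(r)$,
$$S_0=r,\qquad\big(\partial_rS_0,\ r^{-1}\partial_\phi S_0\big)=\frac{(1,\dot\vartheta)}{1+\dot\vartheta^2}.$$
This curve is therefore a gradient line of $S_0$. It lies in $\{y^1\geq0\}$. On $\R^{k+1}$ we put
$$S(y,x)=S_0(|y^1|,x),\qquad v_T(y,x)=\frac2{|DS_0|(|y^1|,x)}.$$

\textit{Step 2: the initial metric.} Choose $T_1$ large and $T_{j+1}\geq4T_j^2$. Mollify $v_{T_j}-2$ with a radial kernel at scale $T_j^{0.8}$, and let $v-2$ be the sum of the resulting functions. The $j$-th summand is supported in $\{|x-T_j|\leq T_j/2\}$. Its derivatives of order $m\geq0$ are bounded by $C\vartheta_0^2(\log T_j)^{-2}T_j^{-0.8m}$. Define
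$$g_0=|\dd y|^2+\dd s^2+\frac{4\tanh^2\!s}{v(y,\log\cosh s)^2}\,\dd\theta^2 .$$
This metric satisfies \eqref{small}, and it tends to $\bar g$ in every $C^m(M)$ as $T_1\to\infty$. It is $\ep$-admissible with constant speed $2$ and $\delta_0(r)=C\ep/\log^2(2+r)$. By the proof of Theorem \ref{thm exist}, its flow is immortal and $\sigma_0$-standard, with $|\nabla^2Y|\leq\eta_0$.

The triple $(g_0,v,0)$ is $\ep$-admissible as well. We apply Theorem \ref{huygens thm} to it with
$$T=T_j,\qquad\eta=\eta_0,\qquad\delta=T^{-1/12},\qquad\tau=T^{1/4},$$
at the times $2t_0+i\tau$, $i=0,1,\ldots$ This is allowed for large $j$, since $\tau|Dv|\leq T^{-1/8}$ on $\{x\geq t_0\}$. In the region $\{t_0\leq x\leq3T\}$ we have $|v-v_T|\leq CT^{-0.15}\leq C\delta$, and $v_T$ varies by at most $C\delta$ over distances up to $3\tau$.

\textit{Step 3: the front is too fast at $y=0$.} Near any point, $S$ has Lipschitz constant $2/v_T$. By Theorem \ref{huygens thm} (2), $\inf_{\Gamma_t}S$ decreases by at most $(2+C\delta)\tau$ in each time step. At time $2t_0$ it is at least $T-Ct_0$. So $\inf_{\Gamma_t}S\geq T-2t-C\delta T$. As $S(0,T)=0$, it follows that
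\begin{equation}\label{slow}
a(0,t')\leq T\qquad\text{for }t'=\tfrac12T-C\delta T .
\end{equation}

By Theorem \ref{huygens thm} (1), if a point $Z$ of our region is behind $\Gamma_t$, then the ball of radius $(v_T(Z)-C\delta)\tau$ about $Z$ is behind $\Gamma_{t+\tau}$. To see this, apply the theorem at the points where segments from $Z$ meet $\Gamma_t$. So if a curve of length $O(T)$ starts behind the front, its end point is behind the front after time $\int v_T^{-1}+C\delta T$, where we integrate with respect to arclength.

The point $(0,3t_0)$ is behind $\Gamma_{2t_0}$. From there we follow the gradient line $\phi=\vartheta(r)$ to $r=r_1$. Along it, $\int v_T^{-1}$ is half the change of $S$, which is at most $\frac12(T-r_1)$. We continue along the chord to $(0,T+r_1)$. This chord has length $2r_1\cos(\vartheta_0/2)$, and $v_T=2$ on it. Hence
\begin{equation}\label{fast}
a(0,t'')\geq T+r_1\qquad\text{for }t''=\tfrac12T+r_1\big(\cos(\vartheta_0/2)-\tfrac12\big)+C\delta T .
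\end{equation}

Now $\delta T=T^{11/12}=o(r_1)$. By \eqref{a u}, \eqref{slow} and \eqref{fast}, the mean value of $\partial_tu(0,\cdot)$ on $[t',t'']$ is at least
$$\frac2{2\cos(\vartheta_0/2)-1}-o(1)\geq2+\tfrac13\vartheta_0^2$$
for large $j$. So $\partial_tu(0,t_j)\geq2+\frac13\vartheta_0^2$ for some times $t_j\to\infty$.

\textit{Step 4: the scalar curvature.} The flow is invariant under $y\mapsto-y$, so $\nabla u(0,t)=0$. At the tip over $y=0$ we therefore have $\nabla x=0$ and $\Delta x=\partial_tu$.

The supersolution in \eqref{harnack} is bounded, and its initial values tend to zero uniformly as $x\to\infty$. Comparison with the barriers $\psi_r$ of \eqref{psi} shows that it is at least $-o(1)$ as $t\to\infty$, uniformly on $M$. At the tip over $y=0$ at time $t_j$ we conclude that
$$R\geq4\,\partial_tu-4-o(1)\geq4+\vartheta_0^2$$
for large $j$. Thus $R_*:=\limsup_{t\to\infty}\sup_MR\geq4+c\,\ep$.

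\textit{Step 5: dimension three.} Let $k=1$. Choose points and times tending to infinity at which $R\to R_*$. By Lemma \ref{far lem}, $z$ is bounded at these points. A subsequence of the pointed flows converges to an eternal flow of bounded curvature whose scalar curvature attains its supremum $R_*>4$ over space and time. By Lemma \ref{limit lem} the underlying manifold is $\R^3$. By the Hamilton--Ivey estimate the curvature operator is nonnegative.

If it were not strictly positive, Hamilton's strong maximum principle would split off a line on some interval $(-\infty,t_*]$. By Lemma \ref{limit lem} and uniqueness \cite{ChenZhu}, the limit would then be $\bar g(t)$. This contradicts $R_*>4$.

By Hamilton's theorem \cite{HamEternal}, a complete, simply connected eternal flow with bounded, strictly positive curvature operator whose scalar curvature attains its supremum is a steady gradient soliton. By Lai \cite{LaiWing}, \cite[Theorem 1.1]{LaiSym}, a three-dimensional steady gradient soliton of positive curvature is the Bryant soliton or a flying wing. Our limit approaches $\R^2\times\mathbb S^1$ as $z\to\infty$, whereas the Bryant soliton is noncollapsed. So the limit is a flying wing.
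\end{proof}

\begin{thebibliography}{99}

\bibitem{Bamler} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. \textbf{228} (2022), 1--215.

\bibitem{BBLL} T. Bourni, T. Buttsworth, R. Lafuente, and M. Langford, \emph{Ancient Ricci flows of bounded girth}, arXiv:2302.04964.

\bibitem{Brendle} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020), 1--102.

\bibitem{ChauSchn} A. Chau and O. C. Schn\"urer, \emph{Stability of gradient K\"ahler-Ricci solitons}, Comm. Anal. Geom. \textbf{13} (2005), 769--800.

\bibitem{ChenZhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{CLN} B. Chow, P. Lu, and L. Ni, \emph{Hamilton's Ricci flow}, Grad. Stud. Math., vol.~77, Amer. Math. Soc., 2006.

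\bibitem{Chu} S.-C. Chu, \emph{Type II ancient solutions to the Ricci flow on surfaces}, Comm. Anal. Geom. \textbf{15} (2007), 195--215.

\bibitem{DS} P. Daskalopoulos and N. \v{S}e\v{s}um, \emph{Eternal solutions to the Ricci flow on $\R^2$}, Int. Math. Res. Not. (2006), Art. ID 83610.

\bibitem{RW} B. de Rijk and J. van Winden, \emph{Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations}, arXiv:2601.05832.

\bibitem{Deruelle} A. Deruelle, \emph{Stability of non compact steady and expanding gradient Ricci solitons}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 2367--2405.

\bibitem{HamSurf} R. S. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. \textbf{71} (1988), 237--262.

\bibitem{HamEternal} R. S. Hamilton, \emph{Eternal solutions to the Ricci flow}, J. Differential Geom. \textbf{38} (1993), 1--11.

\bibitem{Hsu} S.-Y. Hsu, \emph{Large time behaviour of solutions of the Ricci flow equation on $\R^2$}, Pacific J. Math. \textbf{197} (2001), 25--41.

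\bibitem{John} F. John, \emph{Rotation and strain}, Comm. Pure Appl. Math. \textbf{14} (1961), 391--413.

\bibitem{LaiWing} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. \textbf{126} (2024), 297--328.

\bibitem{LaiSym} Y. Lai, \emph{$O(2)$-symmetry of 3D steady gradient Ricci solitons}, Geom. Topol. \textbf{29} (2025); arXiv:2205.01146.

\bibitem{MaWitt} L. Ma and I. Witt, \emph{Stability of cigar soliton}, arXiv:1112.6073.

\bibitem{MNT} H. Matano, M. Nara, and M. Taniguchi, \emph{Stability of planar waves in the Allen--Cahn equation}, Comm. Partial Differential Equations \textbf{34} (2009), 976--1002.

\bibitem{SSS} O. C. Schn\"urer, F. Schulze, and M. Simon, \emph{Stability of Euclidean space under Ricci flow}, Comm. Anal. Geom. \textbf{16} (2008), 127--158.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

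\bibitem{Simon} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002), 1033--1074.

\bibitem{Stern} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022), 259--269.

\bibitem{Wu} L.-F. Wu, \emph{The Ricci flow on complete $\R^2$}, Comm. Anal. Geom. \textbf{1} (1993), 439--472.

\end{thebibliography}

\end{document}
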